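\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cd}{\mathcal{C}^{\dagger}}
\newcommand{\dd}{d^{\dagger}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Metric WPD along every axis]{Metric weak proper discontinuity along every axis of the fine curve graph}
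\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that metric weak proper discontinuity (WPD) holds along every bi-infinite quasi-geodesic in the fine curve graph of a closed orientable surface of positive genus, once a canonical family of cellular sets is collapsed. No smaller collapse suffices. This settles a question of Choi: every loxodromic homeomorphism is WPD in the large-scale sense of Hensel and Le Roux, while it is WPD in Choi's small-scale sense exactly when no nondegenerate continuum has bounded iterates in the universal cover. As an application, we classify loxodromics up to Bestvina--Fujiwara equivalence and characterize those with positive stable commutator length.

\medskip
\noindent{\bf MSC classes:} 20F67, 37E30, 57K20, 57M60
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed connected orientable surface of genus at least $1$, with a metric $d$ of constant curvature. We study the group $\Homeo(S)$ and its identity component $\Homeo_0(S)$ through their action on the fine curve graph $(\Cd(S),\dd)$. This Gromov hyperbolic graph was introduced by J. Bowden, S. Hensel and R. Webb \cite{BHW22}, who used it to produce unbounded quasi-morphisms on $\Homeo_0(S)$.

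For mapping class groups acting on curve graphs, much of the theory rests on the weak proper discontinuity (WPD) of M. Bestvina and K. Fujiwara \cite{BF02}: only finitely many elements almost fix a long piece of a pseudo-Anosov axis. In $\Homeo(S)$ the corresponding sets
\[
\Stab_L(x,y):=\{g\in\Homeo(S): \dd(x,gx)\le L,\ \dd(y,gy)\le L\}
\]
are neighborhoods of the identity when $L\ge2$, so finiteness has to be replaced by something else.

Two replacements have been proposed, both called metric WPD. I. Choi \cite{Cho25} proved that if $\varphi$ is a pseudo-Anosov map relative to a finite set, then for all $\epsilon,L>0$ and a suitable $N$, the set $\Stab_L(\varphi^{-N}x_0,\varphi^Nx_0)$ is covered by finitely many $\epsilon$-balls of the uniform metric. S. Hensel and F. Le Roux \cite{HL25} treated all loxodromics in $\Homeo_0(\mathbb T^2)$. Their conclusion is that the elements of $\Homeo_0(\mathbb{T}^2)$ in this set have lifts to the plane with uniformly bounded displacement. Choi asked whether every loxodromic has the metric WPD property when the genus is at least $2$.

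We answer both readings of this question with one theorem, which does not require the axis to be periodic. For maps from $S$ to a metric space, $d$ will also denote the uniform distance.

\begin{defn}\label{defn:wpd}
Let $(x_n)_{n\in\Z}$ be a quasi-geodesic in $\Cd(S)$ and let $\rho$ be a continuous map from $S$ to a metric space. We say that $(x_n)$ is \emph{WPD modulo $\rho$} if for all $\epsilon,L>0$ there exist $N>0$ and $h_1,\dots,h_M\in\Homeo(S)$ such that
\[
\Stab_L(x_{-N},x_N)\subseteq\bigcup_{i=1}^M\{g: d(\rho g,\rho h_i)<\epsilon\}.
\]
A loxodromic $\varphi\in\Homeo(S)$ has the \emph{metric WPD property} if its orbits $(\varphi^nx_0)_{n\in\Z}$ are WPD modulo $\id_S$.
\end{defn}

Thus ``metric WPD'' will always refer to Choi's property. A subset of $S$ is \emph{cellular} if it is compact and has arbitrarily small closed disc neighborhoods.

\begin{thm}\label{thm:main}
Let $(x_n)_{n\in\Z}$ be any quasi-geodesic in $\Cd(S)$. There is a map $\pi:S\to S$, which is a uniform limit of elements of $\Homeo_0(S)$ and has cellular fibers, such that for every continuous map $\rho$ from $S$ to a metric space,
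\[
(x_n)\text{ is WPD modulo }\rho\iff \rho\text{ is constant on each fiber of }\pi .
\]
The partition into fibers depends only on the two endpoints of $(x_n)$.
\end{thm}

Taking $\rho=\pi$ extends the WPD theorem of Hensel and Le Roux to every genus, every isotopy class and every quasi-geodesic. Let $\wt S$ be the universal cover of $S$.

\begin{cor}\label{cor:coarse}
For every quasi-geodesic $(x_n)_{n\in\Z}$ there is $R>0$ with the following property. For each $L>0$ there exist $N$ and $h_1,\dots,h_M$ such that every $g\in\Stab_L(x_{-N},x_N)$ equals $uh_i$ for some $i$ and some $u\in\Homeo_0(S)$ having a lift that moves each point of $\wt S$ by at most $R$.
\end{cor}

For the orbit of a loxodromic, the fibers have a dynamical description. We call a continuum $\wt K\subseteq\wt S$ \emph{$\varphi$-bounded} if $\sup_{n\in\Z}\diam\wt\varphi^{\,n}(\wt K)<\infty$ for a lift $\wt\varphi$ of $\varphi$.

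\begin{thm}\label{thm:lox}
Let $\varphi\in\Homeo(S)$ be loxodromic, let $\pi$ be the map associated with one of its orbits, and let $\wt\pi$ be a lift of $\pi$.
\begin{enumerate}
\item The fibers of $\wt\pi$ are the maximal $\varphi$-bounded continua. Hence $\varphi$ has the metric WPD property if and only if every $\varphi$-bounded continuum is a point.
\item There is $\Phi\in\Homeo(S)$ with $\pi\varphi=\Phi\pi$. It has the same translation length as $\varphi$, and it has the metric WPD property.
\item Pseudo-Anosov maps relative to finite sets satisfy the criterion in (1). However, the criterion fails on an open and dense subset of the set of all loxodromics.
\end{enumerate}
\end{thm}

So the answer to Choi's question is positive for the large-scale property and negative for his own, and the two properties differ even on the torus. We call $\Phi$ the \emph{model} of $\varphi$. It is well defined up to conjugacy in $\Homeo_0(S)$. If $\varphi$ has the metric WPD property, we may take $\pi=\id$ and $\Phi=\varphi$.

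In higher genus the finite set in Definition \ref{defn:wpd} need not grow as $\epsilon\to0$. This strengthens \cite{Cho25} even for pseudo-Anosov maps. It is false for a linear Anosov map of the torus, because of translations.

\begin{thm}\label{thm:finite}
Suppose that $S$ has genus at least $2$, and let $\varphi,\pi,\Phi$ be as above. The group $E\le \Homeo(S)$ fixing both endpoints of the axis of $\Phi$ contains $\langle\Phi\rangle$ with finite index. For each curve $x_0$ and each $L>0$ there is a finite set $\mathcal F\subseteq E$ such that, for every $\epsilon>0$ and all large $N$,
\[
\Stab_L(\varphi^{-N}x_0,\varphi^Nx_0)\subseteq\bigcup_{H\in\mathcal F}\{g:d(\pi g,H\pi)<\epsilon\}.
\]
\end{thm}

Our application concerns the Bestvina--Fujiwara relation $\sim_\Gamma$, recalled in Section \ref{sec:prelim}, and the stable commutator length $\scl_\Gamma$.

\begin{thm}\label{thm:scl}
Let $S$ have genus at least $1$ and let $\Homeo_0(S)\le\Gamma\le\Homeo(S)$. Let $\varphi,\psi\in\Gamma$ be loxodromic, with models $\Phi,\Psi$.
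\begin{enumerate}
\item $\varphi\sim_\Gamma\psi$ if and only if $\Phi^a$ is conjugate to $\Psi^b$ in $\Gamma$ for some $a,b>0$.
\item $\scl_\Gamma(\varphi)=0$ if and only if some positive power of $\Phi$ is conjugate in $\Gamma$ to its inverse.
\end{enumerate}
\end{thm}

Sufficient conditions for positive scl were known for relative pseudo-Anosov maps \cite{BHW24}, and for torus maps whose rotation set has interior and no point symmetry \cite{HL25}. The latter paper also shows that the scaled rotation set is an invariant of $\sim$ on the torus. Part (1) gives a complete invariant, and part (2) is the analogue of the known criterion for pseudo-Anosov mapping classes \cite{BF02,BBF16}.

The model itself is not new. A. Garc\'ia-Sassi and F. Tal constructed it by collapsing maximal bounded continua, first on the torus \cite{GT24} and recently for all homeomorphisms isotopic to a pseudo-Anosov map relative to a finite invariant set \cite{GT26}. In $\Homeo_0(S)$ these are exactly the loxodromics \cite{BHMMW22,GM23}. They prove, among other things, that the model is continuum-wise expansive and has the same translation length. We do not use their results. What we add is a construction from an arbitrary pair of boundary points, the identification of the fibers as the exact obstruction to metric WPD, and the consequences above.

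As in \cite{Cho25}, we cover $S$ by finitely many discs whose images under the joint stabilizer stay small. There, smallness comes from the invariant foliations. Here a disc counts as small if a long piece of $(x_n)$ stays close to the set of curves avoiding it. The key point, Proposition \ref{prop:union}, is that two intersecting small discs lie in a third one. It is proved with a version of the subsurface projection of Masur and Minsky \cite{MM00}; see \cite{LT24} for such projections in the fine setting.

\section{Preliminaries}\label{sec:prelim}

A \emph{curve} is an essential simple closed curve in $S$, and a \emph{disc} is an embedded closed disc. The vertices of $\Cd(S)$ are the curves. Two curves are adjacent if they are disjoint or, on the torus, if they meet in a single point and cross there. This graph is connected and hyperbolic, and $\Homeo_0(S)$ contains loxodromics with disjoint fixed point pairs \cite{BHW22}. The translation length $\tau(g)=\lim_n\dd(x,g^nx)/n$ is continuous on $\Homeo(S)$ \cite[Theorem 1.1]{BHMMW22}. If $\tau(g)>0$, then $g$ is \emph{loxodromic}, and $g^+,g^-$ denote its attracting and repelling points in $\partial\Cd(S)$.

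We use freely that finite graphs embedded in $S$ are tame, and that homotopic homeomorphisms of $S$ are isotopic.

\begin{fact}\label{fact:basic}
\begin{enumerate}
\item For each curve $x$, all $g$ close enough to $\id$ satisfy $\dd(x,gx)\le2$. Hence if $g_j\to g$, then $\dd(g_jx,gx)\le2$ for large $j$.
\item There is $b\ge1$ such that $\dd(x,y)\le b$ whenever $x\cap y$ has at most two components.
\item If $x$ is a curve, $D$ is a disc and $x\cap D$ is connected or empty, then some curve is disjoint from $x\cup D$.
\end{enumerate}
\end{fact}

\begin{proof}
For (1), a curve disjoint from $x$ is also disjoint from $gx$ when $g$ is near $\id$. In (2), $x\cup y$ is a graph with boundedly many edges, so such pairs form finitely many $\Homeo(S)$-orbits. In (3), the component of $x\cup D$ containing $x$ has a thin annular regular neighborhood; take one of its boundary curves.
\end{proof}

\begin{fact}\label{fact:fill}
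Let $W\subseteq S$ be a compact connected subsurface containing no curve. There is a disc $\widehat W\supseteq W$ with $\partial\widehat W\subseteq\partial W$. A connected set missing $W$ either lies in $\widehat W$ or misses it; in particular, a curve missing $W$ misses $\widehat W$.

Consequently, if a continuum $K$ lies in a disc and misses finitely many given curves, then $K$ lies in the interior of a smooth disc missing those curves.
\end{fact}

\begin{proof}
Each component of $\partial W$ bounds a disc. If none of these discs contained $W$, then $W$ would be $S$ minus finitely many disjoint open discs, and would contain a curve. This gives $\widehat W$, and the dichotomy holds because $\partial \widehat W\subseteq W$. For the last assertion, take for $W$ a small smooth neighborhood of $K$.
\end{proof}

Quasi-geodesics are indexed by integers. We need the following standard consequences of the Morse lemma and of the thinness of quadrilaterals \cite[III.H]{BH99}.

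\begin{fact}\label{fact:morse}
Fix quasi-geodesic constants. There is $Q$, and for each $L$ there is $L'$, such that the following hold.
\begin{enumerate}
\item Two quasi-geodesic segments with $L$-close corresponding endpoints are at Hausdorff distance at most $L'$. Each point of the first that is not among its first or last $L'$ terms is $Q$-close to the second.
\item Bi-infinite quasi-geodesics with the same endpoints are at Hausdorff distance at most $Q$.
\item An isometry moves all points of a quasi-geodesic by at most $L'$ in each of two cases: it moves the endpoints of a segment by at most $L$; or it fixes both ends of a bi-infinite quasi-geodesic and moves one of its points by at most $L$.
\end{enumerate}
\end{fact}

We also use two classical theorems on surfaces. The first is Moore's theorem, in the form given by \cite{RS38,You48}; see also \cite[\S25]{Dav86}.

\begin{thm}\label{thm:moore}
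Let $\mathcal R\subseteq S\times S$ be a closed equivalence relation with cellular classes. Then $S/\mathcal R$ is homeomorphic to $S$, and the quotient map is a uniform limit of homeomorphisms.
\end{thm}

The approximating homeomorphisms are eventually isotopic to one another. Composing with the inverse of one of them, we may regard the quotient map as a uniform limit of elements of $\Homeo_0(S)$.

\begin{thm}[{\cite{MZ55}, see also \cite{Par19}}]\label{thm:lie}
A locally compact group acting continuously and faithfully on a connected surface is a Lie group.
\end{thm}

Finally, let $\varphi,\psi$ be loxodromics in a group $\Gamma\le\Homeo(S)$. We write $\varphi\sim_\Gamma\psi$ if there is $L$ such that, for arbitrarily large $N$, there are $g\in\Gamma$ and integers $m<m'$ with
\[
\dd(g\varphi^{-N}x_0,\psi^{m}x_0)\le L,\qquad \dd(g\varphi^{N}x_0,\psi^{m'}x_0)\le L.
\]
This is an equivalence relation, unaffected by taking positive powers or conjugating in $\Gamma$ \cite{BF02}. By Bavard duality \cite{Bav91}, $\scl_\Gamma(\varphi)=0$ if and only if every homogeneous quasi-morphism on $\Gamma$ vanishes at $\varphi$.

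\begin{thm}[{\cite[Proposition 5]{BF02}}]\label{thm:BF}
If $\varphi\not\sim_\Gamma\varphi^{-1}$, then some homogeneous quasi-morphism on $\Gamma$ does not vanish at $\varphi$.
\end{thm}

\section{Proof}

For a curve $x$ and a compact set $K\subseteq S$, put
\[
\Delta(x,K):=\inf\{\dd(x,y): y\text{ is a curve disjoint from }K\}.
\]
This is $1$-Lipschitz in $x$, and $\Delta(gx,gK)=\Delta(x,K)$ for all $g\in\Homeo(S)$.

\subsection{Projecting away from a disc}

Let $D$ be a disc, identified with the unit disc. Call a curve $z$ \emph{radial} if $z\cap D$ is empty, a point, or the union of two radii. If $z,z'$ are radial, then $z\setminus D$ is connected and $z\cap z'\cap D$ is connected or empty. For a curve $y$, let $\Pi_D(y)$ be the set of radial curves $z$ with $z\setminus D\subseteq y$.

\begin{lem}\label{lem:proj}
\begin{enumerate}
\item $\Pi_D(y)$ is nonempty, and equals $\{y\}$ if $y$ misses $D$.
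\item If $y,y'$ are adjacent, $z\in\Pi_D(y)$ and $z'\in\Pi_D(y')$, then $\dd(z,z')\le b$.
\item If $z\in\Pi_D(y)$, then $\dd(y,z)\le(b+1)\Delta(y,D)$.
\item Any two curves missing $D$ are joined by a sequence $(w_i)$ of curves missing $D$ with $|i-j|\le\dd(w_i,w_j)\le(b+2)|i-j|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is clear if $y\cap D$ has at most one point. Otherwise each component of $y\setminus D$ is an open arc with distinct endpoints on $\partial D$, and adding two radii closes it up to a simple loop through the center. All but finitely many of these arcs lie in a slightly larger disc. Hence $y$ is freely homotopic to a product of the finitely many remaining loops, and one of them is essential.

(2) The set $z\cap z'$ has at most one component in $D$ and at most one point outside $D$. Apply Fact \ref{fact:basic}(2).

(3) Let $y'$ miss $D$, with $\dd(y,y')=\Delta(y,D)$. Applying (1) and (2) along a geodesic from $y$ to $y'$ gives $\dd(z,y')\le b\,\dd(y,y')$.

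(4) Let $y,y'$ miss $D$, and let $y=y_0,\dots,y_n=y'$ be a geodesic. For $0<i<n$ choose $z_i\in\Pi_D(y_i)$, and use Fact \ref{fact:basic}(3) to replace it by an adjacent curve missing $D$. We obtain a chain of curves missing $D$, from $y$ to $y'$, with $\dd(y,y')$ steps of size at most $b+2$. Now take such a chain $(w_i)$ with as few steps as possible. By minimality, the construction applied to $w_i$ and $w_j$ shows that $|i-j|\le\dd(w_i,w_j)$.
\end{proof}

\subsection{Small discs}

Fix a quasi-geodesic $(x_n)_{n\in\Z}$. By Lemma \ref{lem:proj}(4) and Fact \ref{fact:morse}(1), there is $A\ge1$, and for each $L$ an integer $c(L)\ge0$, with the following property. If $D$ is a disc and $\Delta(x_m,D),\Delta(x_{m'},D)\le L$, then $\Delta(x_k,D)\le A$ for $m+c(L)\le k\le m'-c(L)$. Note that $A$ does not depend on $L$. For $n\ge0$ define
\[
\D_n:=\{\text{discs }D:\Delta(x_k,D)\le A\text{ for all }|k|\le n\}.
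\]
These families decrease with $n$, and
\begin{equation}\label{eqn:recog}
\Delta(x_{-m},D),\ \Delta(x_{m'},D)\le L\ \text{ for some } m,m'\ge n+c(L)\quad\Longrightarrow\quad D\in\D_n.
\end{equation}
Every curve is adjacent to a curve missing a given point. Hence the interiors of the members of $\D_n$ cover $S$. Also, membership in $\D_n$ is witnessed by finitely many curves, so a small enlargement of a member of $\D_n$ is again a member.

\begin{prop}\label{prop:union}
There is $c>0$ such that, for all $n\ge0$, the union of two intersecting members of $\D_{n+c}$ lies in the interior of a member of $\D_n$.
\end{prop}

\begin{proof}
Let $A':=A+2A(b+1)$. Choose $c>c(A'+1)$ so large that
\begin{equation}\label{eqn:far}
\dd(x_{-m},x_m)>2A'+2b\qquad\text{for all } m\ge c.
\end{equation}
Put $m=n+c$ and let $D,D'\in\D_m$ intersect. Enlarge them slightly to smooth members of $\D_m$ with transverse boundaries. Then $W:=D\cup D'$ is a compact connected subsurface containing the original discs in its interior.

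For $k=\pm m$, choose a curve $y_k$ missing $D'$ with $\dd(x_k,y_k)\le A$, and choose $z_k\in\Pi_D(y_k)$. Since $\Delta(y_k,D)\le2A$, Lemma \ref{lem:proj}(3) gives $\dd(x_k,z_k)\le A'$. By construction, $z_k\setminus D$ is a connected set disjoint from $W$.

Suppose that $W$ contains a curve $e$, and take $w\in\Pi_D(e)$. Then $w\subseteq W$, so $z_k\cap w\subseteq D$. As both curves are radial, this intersection is connected or empty. Hence $\dd(z_k,w)\le b$ for $k=\pm m$, which contradicts \eqref{eqn:far}.

So $W$ contains no curve, and Fact \ref{fact:fill} provides the disc $\widehat W$. The set $z_k\setminus D$ cannot lie in $\widehat W$, because $z_k$ is essential. Therefore it misses $\widehat W$, and $z_k\cap\widehat W=z_k\cap D$ is connected or empty. By Fact \ref{fact:basic}(3), $\Delta(x_k,\widehat W)\le A'+1$ for $k=\pm m$. Now \eqref{eqn:recog} gives $\widehat W\in\D_n$.
\end{proof}

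\subsection{The decomposition}

Let $U_n\subseteq S\times S$ be the set of pairs that lie in the interior of a common member of $\D_n$. It is an open symmetric neighborhood of the diagonal. Proposition \ref{prop:union} gives $U_{n+c}\circ U_{n+c}\subseteq U_n$, and therefore
\[
\overline{U_{n+2c}}\subseteq U_{n+2c}\circ U_{n+2c}\circ U_{n+2c}\subseteq U_n .
\]
It follows that $\mathcal R:=\bigcap_nU_n=\bigcap_n\overline{U_n}$ is a closed equivalence relation. By compactness, every neighborhood of $\mathcal R$ contains some $U_n$.

\begin{claim}\label{claim:cell}
Every class of $\mathcal R$ is cellular.
\end{claim}

\begin{proof}
Let $K$ be the class of $p$, and let $V_n:=\{q:(p,q)\in U_n\}$. This set is a union of open discs containing $p$, so it is open and connected. Since $\overline{V_{n+2c}}\subseteq V_n$, the set $K=\bigcap_n\overline{V_n}$ is a continuum, and each of its neighborhoods contains some $V_n$.

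Every loop in $V_{n+c}$ is nullhomotopic in $V_n$. Indeed, cut the loop into finitely many paths, each in the interior of a disc $D_i\in\D_{n+c}$ with $p\in\inte D_i$. Join both endpoints of the $i$-th path to $p$ within $D_i$. This expresses the loop, up to homotopy, as a product of loops at $p$, each contained in some $D_i\cup D_{i+1}$. By Proposition \ref{prop:union}, each such union lies in an open disc contained in $V_n$.

Now let $W\subseteq V_{n+c}$ be a compact connected subsurface with $K$ in its interior. It contains no curve, so $\widehat W$ is defined, and $\partial\widehat W$ is nullhomotopic in $V_n$. Since $S$ has positive genus, $\partial\widehat W$ is not nullhomotopic in $S\setminus\{q\}$ for any $q\in\inte\widehat W$. Hence $\widehat W\subseteq V_n$.
\end{proof}

By Theorem \ref{thm:moore}, there are $k_j\in\Homeo_0(S)$ converging uniformly to a surjective map $\pi:S\to S$ whose fibers are the classes of $\mathcal R$. Lifting a homotopy from $\id$ to $\pi$ gives a lift $\wt\pi$ that commutes with the deck group. Let $r<\infty$ be its maximal displacement. Since the fibers of $\pi$ lie in discs, the fibers of $\wt\pi$ are their lifts. They are continua of diameter at most $2r$.

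\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\rho$ is constant on the classes of $\mathcal R$, and let $\epsilon,L>0$. Choose $n$ such that $d(\rho p,\rho q)<\epsilon/3$ for all $(p,q)\in U_n$, and put $N:=n+c(A+L)$. Cover $S$ by the interiors of discs $D_1,\dots,D_T\in\D_N$, and pick $p_t\in\inte D_t$.

Let $g\in\Stab_L(x_{-N},x_N)$. Then
\[
\Delta(x_{\pm N},gD_t)\le L+\Delta(gx_{\pm N},gD_t)\le L+A,
\]
so $gD_t\in\D_n$ by \eqref{eqn:recog}. Hence $d(\rho gp,\rho gp_t)<\epsilon/3$ for all $p\in\inte D_t$. The tuples $(\rho gp_1,\dots,\rho gp_T)$ lie in the compact space $\rho(S)^T$. So there are $h_1,\dots,h_M\in\Stab_L(x_{-N},x_N)$ such that the tuple of any $g$ in this set is coordinatewise $\epsilon/3$-close to the tuple of some $h_i$. The triangle inequality gives $d(\rho g,\rho h_i)<\epsilon$.

Conversely, suppose that $(p,q)\in\mathcal R$ and $\epsilon:=d(\rho p,\rho q)/3>0$. We show that Definition \ref{defn:wpd} fails for this $\epsilon$ and $L=2A$. Let $N$ and $h_1,\dots,h_M$ be given. Take $D\in\D_N$ with $p,q\in\inte D$. Choose $p'\in\inte D\setminus\{p\}$ so near $p$ that $d(\rho h_ip,\rho h_ip')<\epsilon$ for all $i$. Let $g$ be supported in $D$, with $gp=p$ and $gp'=q$. It fixes curves that are $A$-close to $x_{-N}$ and $x_N$, so $g\in\Stab_{2A}(x_{-N},x_N)$. If $d(\rho g,\rho h_i)<\epsilon$ for some $i$, then $d(\rho p,\rho q)<3\epsilon$, a contradiction.

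Finally, consider two quasi-geodesics with the same unordered pair of endpoints. By Fact \ref{fact:morse}(2) and \eqref{eqn:recog}, each family $\D_n$ of one contains some family $\D_m$ of the other. Hence they define the same relation $\mathcal R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coarse}]
Apply Theorem \ref{thm:main} with $\rho=\pi$ and a fixed $\epsilon$ smaller than the injectivity radius. If $d(\pi g,\pi h_i)<\epsilon$, then $u:=gh_i^{-1}$ satisfies $d(\pi u,\pi)<\epsilon$. Homotope $\id$ to $\pi$, then $\pi$ to $\pi u$ along short geodesics, and then $\pi u$ to $u$. Thus $u\in\Homeo_0(S)$, and the lifted homotopy ends at a lift of $u$ with displacement at most $R:=2r+\epsilon$.
\end{proof}

\subsection{Loxodromics}

The next lemma is a variant of the crossing number estimates in \cite{BHMMW22,GM23}.

\begin{lem}\label{lem:width}
For each curve $x_0$ and each $w>0$ there is $L$ with the following property. If $\wt K\subseteq\wt S$ is a continuum of diameter at most $w$ whose projection $K$ lies in a disc, then $\Delta(x_0,K)\le L$.
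\end{lem}

\begin{proof}
Fix a smooth map $\theta:S\to\R/\Z$ that is not nullhomotopic, with Lipschitz constant $\lambda$. Every regular level set of a smooth map homotopic to $\theta$ is dual to a nonzero cohomology class, so it contains a curve. Let $z$ be such a curve for $\theta$ itself.

On an open disc containing $K$, the map $\theta$ has a real-valued lift. The bound on $\diam\wt K$ lets us choose this lift with absolute value at most $\lambda w+1$ on $K$. Using a cutoff function, we get a smooth $u:S\to\R$ with $|u|\le\lambda w+2$ and $u\equiv\theta \pmod 1$ on $K$.

Fix an integer $m>4(\lambda w+2)$ and put $\theta_j:=\theta-\frac jm u$ for $0\le j\le m$. Choose a regular value $v_j$ of $\theta_j$ at distance less than $1/8$ from $(m-j+1)/2$ in $\R/\Z$, and a curve $z_j\subseteq\theta_j^{-1}(v_j)$. The maps $\theta_j,\theta_{j+1}$ differ by less than $1/4$, while $v_j,v_{j+1}$ differ by more than $1/4$. So $z_j$ and $z_{j+1}$ are disjoint. Moreover, $z_0$ is equal to or disjoint from $z$, and $z_m$ misses $K$ because $\theta_m=0$ on $K$. Hence $\Delta(x_0,K)\le\dd(x_0,z)+m+1$.
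\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lox}]
Let $x_n=\varphi^nx_0$. Both $\varphi$ and $\varphi^{-1}$ send $\D_{n+1}$ into $\D_n$, so they preserve $\mathcal R$. Hence there is a homeomorphism $\Phi$ with $\pi\varphi=\Phi\pi$. We choose lifts with $\wt\pi\wt\varphi=\wt\Phi\wt\pi$.

(1) The fibers of $\wt\pi$ are permuted by $\wt\varphi$ and have diameter at most $2r$, so they are $\varphi$-bounded. Conversely, let $\wt K$ be a $\varphi$-bounded continuum, and suppose that $\wt\pi(\wt K)$ is not a point. Take $p\in\wt K$ and a closed ball $\wt B$ centered at $\wt\pi(p)$ that does not contain $\wt\pi(\wt K)$ and projects homeomorphically to a disc $B\subseteq S$. Let $\wt K_0$ be the component of $p$ in $\wt K\cap\wt\pi^{-1}(\wt B)$. By the boundary bumping theorem for continua, $\wt\pi(\wt K_0)$ meets $\partial\wt B$.

The projection $K_0$ of $\wt K_0$ lies in $\pi^{-1}(B)$. It therefore lies in the disc $k_j^{-1}(B')$, where $B'$ is a slight enlargement of $B$ and $j$ is large. Lemma \ref{lem:width}, applied to the continua $\wt\varphi^{-k}\wt K_0$, gives $L$ with
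\[
\Delta(x_k,K_0)=\Delta(x_0,\varphi^{-k}K_0)\le L\qquad\text{for all }k\in\Z.
\]
By Fact \ref{fact:fill} and \eqref{eqn:recog}, for each $n$ the set $K_0$ lies in the interior of a member of $\D_n$. So $\pi(K_0)$ is a point. Then so is the connected set $\wt\pi(\wt K_0)$, a contradiction. This proves the first assertion. The second follows from Theorem \ref{thm:main} with $\rho=\id$.

(2) We have $d(k_j\varphi k_j^{-1},\Phi)=d(k_j\varphi,\Phi k_j)\to d(\pi\varphi,\Phi\pi)=0$. Thus
\begin{equation}\label{eqn:conj}
k_j\varphi k_j^{-1}\longrightarrow\Phi\quad\text{in }\Homeo(S),
\end{equation}
and $\tau(\Phi)=\tau(\varphi)$ by continuity. Let $\wt K$ be a $\Phi$-bounded continuum. Since $\wt\pi$ is a proper surjection with connected fibers, $\wt\pi^{-1}(\wt K)$ is a continuum. Its $n$-th iterate $\wt\pi^{-1}(\wt\Phi^n\wt K)$ has diameter at most $\diam\wt\Phi^n\wt K+2r$. By (1), $\wt K$ is a point. Applying (1) to $\Phi$ shows that $\Phi$ has the metric WPD property.

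(3) Let $\varphi$ be pseudo-Anosov relative to a finite set, with stretch factor $\lambda$; it is loxodromic by \cite{BHW22}. Suppose that a fiber $K$ of $\pi$ is not a point. Take a regular point $p\in K$ and a foliated flat square centered at $p$ that does not contain $K$. A subcontinuum of $K$ joins $p$ to the boundary within the square, so its projection to one of the two axes contains a nondegenerate segment $J$. Replacing $\varphi$ by $\varphi^{-1}$ if needed, assume that $J$ is unstable. In the flat metric, every point of $\varphi^nJ$ is within $O(\lambda^{-n})$ of $\varphi^nK$. The unstable foliation is minimal \cite{FLP79}, so the long leaf segments $\varphi^nJ$ converge to $S$ in the Hausdorff metric. Hence so do the fibers $\varphi^nK$. This forces $\pi$ to be constant, which is absurd.

For the last assertion, consider the following open condition on $\varphi$: there are discs $D_1\subseteq D_2$ and $k\ge1$ with
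\begin{equation}\label{eqn:trap}
\varphi^{-k}(D_1)\subseteq\inte D_1,\qquad\varphi^k(D_2)\subseteq\inte D_2 .
\end{equation}
Under this condition every iterate of $D_1$ lies in one of the discs $D_2,\dots,\varphi^{k-1}(D_2)$, so a lift of $D_1$ is $\varphi$-bounded. The loxodromics form an open set, so it remains to see that the condition is dense in $\Homeo(S)$.

After a small perturbation closing up a recurrent orbit, $\varphi$ has a periodic point $p$, of least period $k$. Take a small disc neighborhood $B$ of $p$ missing the rest of the orbit. Take disc neighborhoods $D_1\subseteq\inte D_2$ of $p$ so small that $D_2\cup\varphi^k(D_2)\subseteq\inte B$ and $\varphi^i(D_2)\cap B=\emptyset$ for $0<i<k$. By the annulus theorem, there is $u$ supported in $B$ with $D_1\subseteq\inte u\varphi^k(D_1)$ and $u\varphi^k(D_2)\subseteq\inte D_2$. Since $(u\varphi)^k=u\varphi^k$ on $D_2$, the perturbation $u\varphi$ satisfies \eqref{eqn:trap}.
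\end{proof}

\begin{rem}
The continuous function $\tau$ takes every positive value on $\Homeo_0(S)$. By Theorem \ref{thm:lox}(2), every positive number is thus the translation length of a map with the metric WPD property. Relative pseudo-Anosov maps account for only countably many conjugacy classes of such maps.
\end{rem}

\begin{rem}\label{rem:acyl}
The number $M$ cannot be bounded in terms of $L$ uniformly over all axes, even in Corollary \ref{cor:coarse}. So Bowditch's acylindricity theorem \cite{Bow08} has no analogue here, even up to isotopy.

Indeed, a Dehn twist has $\tau=0$, and its isotopy class contains loxodromics: take $u^nT$, where $u\in\Homeo_0(S)$ is loxodromic, $T$ is a representative with $Tu^+\ne u^-$, and $n$ is large. By continuity, for each $m$ this class contains some $\varphi$ with $\tau(\varphi)=1/m$. A curve $x_0$ on a uniform quasi-geodesic from $\varphi^-$ to $\varphi^+$ satisfies $\dd(x_0,\varphi^kx_0)\le|k|\tau(\varphi)+C$, where $C$ depends only on the hyperbolicity constant. So the pairwise non-isotopic maps $\varphi,\dots,\varphi^m$ lie in $\Stab_{C+1}(\varphi^{-N}x_0,\varphi^Nx_0)$ for every $N$.
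\end{rem}

\section{Application}

\subsection{Symmetries of an axis}

Fix a curve $x_0$. We first show that coarse symmetries of longer and longer pieces of an axis converge to actual symmetries.

\begin{lem}\label{lem:compact}
Let $\Phi,\Psi$ be loxodromics with the metric WPD property, and put $x_n=\Phi^nx_0$ and $y_n=\Psi^nx_0$. Let $g_j\in\Homeo(S)$ and $n_j,a_j,b_j\to+\infty$ be such that
\[
\dd(g_jx_0,y_0),\qquad\dd(g_jx_{-n_j},y_{-a_j}),\qquad\dd(g_jx_{n_j},y_{b_j})
\]
are bounded. Then a subsequence of $(g_j)$ converges in $\Homeo(S)$ to some $H$ with $H\Phi^+=\Psi^+$ and $H\Phi^-=\Psi^-$.
\end{lem}

\begin{proof}
By Fact \ref{fact:morse}(1), there are $L'$ and a function $s(n)\to\infty$, both independent of $j$, such that for $0\le n\le n_j$ and each choice of sign, $g_jx_{\pm n}$ is $L'$-close to $y_{\pm m}$ for some $m\ge s(n)$.

Write $\D_n(\Phi)$ and $\D_n(\Psi)$ for the families of discs of the two orbits, and let $\epsilon>0$. The relation $\mathcal R$ of $\Psi$ is the diagonal, so there is $n'$ such that all members of $\D_{n'}(\Psi)$ have diameter at most $\epsilon$. By \eqref{eqn:recog}, there is $n$ such that $g_j$ sends $\D_n(\Phi)$ into $\D_{n'}(\Psi)$ whenever $n_j\ge n$. The interiors of the members of $\D_n(\Phi)$ cover $S$, so $(g_j)$ is equicontinuous. By symmetry, so is $(g_j^{-1})$.

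The Arzel\`a--Ascoli theorem gives a subsequence converging to a homeomorphism $H$. By Fact \ref{fact:basic}(1), each $Hx_{\pm n}$ is $(L'+2)$-close to some $y_{\pm m}$ with $m\ge s(n)$. Thus $H\Phi^\pm=\Psi^\pm$.
\end{proof}

\begin{prop}\label{prop:E}
Let $\Phi$ be a loxodromic with the metric WPD property. Let $E\le\Homeo(S)$ be the group fixing both $\Phi^+$ and $\Phi^-$, let $E_0$ be its identity component, and let $B_L:=\{g\in E:\dd(x_0,gx_0)\le L\}$.
\begin{enumerate}
\item $E$ is a Lie group, and each $B_L$ is relatively compact in $E$.
\item If $u\in E$ is loxodromic, then every element of $uE_0$ is conjugate to $u$ by an element of $E_0$.
\item If $S$ has genus at least $2$, then $E$ is discrete, and each $B_L$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Fact \ref{fact:morse}(3), the elements of $B_L$ move every $\Phi^nx_0$ by at most $L'$. So Lemma \ref{lem:compact} shows that $B_L$ is relatively compact in $E$. Since $B_2$ is a neighborhood of $\id$ in $E$, the group $E$ is locally compact, and Theorem \ref{thm:lie} applies.

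(2) The element $u$ has the same pair of endpoints as $\Phi$. Hence it has the metric WPD property, and all $u$-bounded continua are points. Suppose that $\Ad(u)$ fixes a nonzero vector. Then $u$ commutes with a nontrivial one-parameter subgroup $(h_t)$, and $\wt u$ commutes with the lifted flow $(\wt h_t)$. The iterates of a trajectory $\{\wt h_tp:0\le t\le1\}$ are again such trajectories, and these have uniformly bounded diameter. So every trajectory is a point, a contradiction.

Therefore the map $E_0\to E_0$, $w\mapsto u^{-1}wuw^{-1}$, has invertible differential $\Ad(u^{-1})-1$ at the identity. It follows that the $E_0$-conjugacy class of $u$ is open in $uE_0$. Let $u'$ lie in the closure of this class. Then $\tau(u')=\tau(u)>0$, so the class of $u'$ is open as well, and hence meets the class of $u$. Thus the class of $u$ is also closed, and it equals the connected set $uE_0$.

(3) Let $(h_t)$ be a one-parameter subgroup of $E$. By Fact \ref{fact:basic}(1), the compact set $\{h_t:0\le t\le1\}$ lies in some $B_L$. So the conjugates $\Phi^nh_t\Phi^{-n}$, for $n\in\Z$ and $0\le t\le1$, lie in $B_{L'}$, and hence in a compact subset of $\Homeo_0(S)$.

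In genus at least $2$, each element of $\Homeo_0(S)$ has a unique lift commuting with the deck group, and the maximal displacement of this lift is a continuous function. Hence the maps $\wt\Phi^n\wt h_t\wt\Phi^{-n}$ have uniformly bounded displacement. This means that each trajectory $\{\wt h_tp:0\le t\le1\}$ is $\Phi$-bounded, so it is a point. Thus $E_0$ is trivial.
\end{proof}

To pass from a loxodromic to its model, we use the maps $k_j\in \Homeo_0(S)$ converging to $\pi$.

\begin{lem}\label{lem:model}
Let $\varphi$ be a loxodromic with model $\Phi$. There is $L_0$ such that, for each $n\in\Z$, we have $\dd(k_j\varphi^nx_0,\Phi^nx_0)\le L_0$ for all large $j$.
\end{lem}

\begin{proof}
Since $d(k_ik_j^{-1},\id)=d(k_i,k_j)$, Fact \ref{fact:basic}(1) gives $\dd(k_i^{-1}x_0,k_j^{-1}x_0)\le2$ for all large $i,j$. So $\dd(x_0,k_j^{-1}x_0)$ is bounded. By \eqref{eqn:conj}, $k_j\varphi^nk_j^{-1}\to\Phi^n$. Hence for large $j$,
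\[
\dd(k_j\varphi^nx_0,\Phi^nx_0)\le\dd(k_j\varphi^nx_0,k_j\varphi^nk_j^{-1}x_0)+2=\dd(x_0,k_j^{-1}x_0)+2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By Fact \ref{fact:morse}(2), $E=\langle\Phi\rangle B_Q$ for some $Q$. Since $B_Q$ is finite, $\langle\Phi\rangle$ has finite index.

By Fact \ref{fact:morse}(3), there is $L'\ge L$, independent of $N$, such that the elements of $\Stab_L(\varphi^{-N}x_0,\varphi^Nx_0)$ move $x_0$ by at most $L'$. Let $\mathcal F$ be the finite set $B_{L'+2L_0+2}$. If the conclusion fails, then there are $\epsilon>0$, $N_i\to\infty$ and $g_i\in\Stab_L(\varphi^{-N_i}x_0,\varphi^{N_i}x_0)$ with $d(\pi g_i,H\pi)\ge\epsilon$ for all $H\in\mathcal F$.

Choose $j(i)\to\infty$ such that the bound of Lemma \ref{lem:model} holds for $j=j(i)$ and $n=0,\pm N_i$. Then $g_i':=k_{j(i)}g_ik_{j(i)}^{-1}$ moves $x_0$ and $\Phi^{\pm N_i}x_0$ by at most $L'+2L_0$. By Lemma \ref{lem:compact} and Fact \ref{fact:basic}(1), a subsequence of $(g_i')$ converges to some $H\in\mathcal F$. Along it, $d(k_{j(i)}g_i,Hk_{j(i)})=d(g_i',H)\to0$. Therefore $d(\pi g_i,H\pi)\to0$, a contradiction.
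\end{proof}

\subsection{Quasi-morphisms}

\begin{proof}[Proof of Theorem \ref{thm:scl}]
The group $\Gamma$ is open and closed in $\Homeo(S)$, so $\Phi,\Psi\in\Gamma$ by \eqref{eqn:conj}.

(1) Lemma \ref{lem:model} gives $\varphi\sim_\Gamma\Phi$ and $\psi\sim_\Gamma\Psi$. This proves the ``if'' direction.

Conversely, suppose that $\Phi\sim_\Gamma\Psi$, and let $g_j\in\Gamma$ witness this for $N=n_j\to\infty$. By Fact \ref{fact:morse}(1), $g_jx_0$ is uniformly close to the $\Psi$-orbit of $x_0$. After composing $g_j$ with a power of $\Psi$, the hypotheses of Lemma \ref{lem:compact} hold. We obtain $H\in\Gamma$ such that $\Theta:=H\Phi H^{-1}$ has the same attracting point and the same repelling point as $\Psi$.

Apply Proposition \ref{prop:E} to $\Psi$. By Fact \ref{fact:morse}(2), there are $Q$ and integers $m(n)$, tending to $+\infty$ with $n$, such that $\Psi^{-m(n)}\Theta^n\in B_Q$. The relatively compact set $B_Q$ meets only finitely many cosets of the open normal subgroup $E_0$. So there are $n<n'$ with $m(n)<m(n')$ for which these elements agree in $E/E_0$. With $a=n'-n$ and $b=m(n')-m(n)$, this says that $\Theta^a\in\Psi^bE_0$. By Proposition \ref{prop:E}(2), $\Theta^a$ is conjugate to $\Psi^b$ by an element of $E_0\le\Homeo_0(S)\le\Gamma$.

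(2) The model of $\varphi^{-1}$ is $\Phi^{-1}$. If $\scl_\Gamma(\varphi)=0$, then $\varphi\sim_\Gamma\varphi^{-1}$ by Theorem \ref{thm:BF}. By (1), $\Phi^a$ is conjugate to $\Phi^{-b}$ for some $a,b>0$, and comparing translation lengths gives $a=b$.

Conversely, suppose that a positive power of $\Phi$ is conjugate to its inverse. Let $q$ be a homogeneous quasi-morphism on $\Gamma$, with defect $\delta$. Then $q(\Phi)=0$. We finish with the automatic continuity argument due to Kotschick (see the appendix of \cite{BHW22}).

There is a neighborhood $O$ of $\id$ whose elements are products of boundedly many homeomorphisms supported in discs \cite{EK71}, and each such factor is a commutator in $\Homeo_0(S)$ \cite{And58}. So $|q|\le C$ on $O$, for some $C$. For each $n$, \eqref{eqn:conj} gives $k_j\varphi^nk_j^{-1}\in O\Phi^n$ for large $j$. Hence
\[
n|q(\varphi)|=|q(k_j\varphi^nk_j^{-1})|\le C+|q(\Phi^n)|+\delta=C+\delta
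\]
for all $n>0$. Thus $q(\varphi)=0$, and $\scl_\Gamma(\varphi)=0$ by Bavard duality.
\end{proof}

\end{document}
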